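\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Confinement of eigenfunctions by diffraction at corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
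We consider the Laplacian on a planar domain with two parallel sides, or on a translation surface. For almost every value of a stretching parameter, we find eigenfunctions asymptotic in $L^2$ to the Dirichlet modes of a channel of periodic orbits, extended by zero. The rays grazing the corners at the edge of the channel thus act as perfect mirrors. On almost every translation surface of genus at least two this happens in every cylinder, which establishes for these surfaces the superscars predicted by Bogomolny and Schmit. We also obtain polygons and ergodic billiards with eigenfunctions that leave a fixed open set entirely, so that observability of the Schr\"odinger equation fails.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and its history}
A wave striking a corner produces a diffracted wave in addition to the waves of geometric optics. Its singularities were located by Cheeger--Taylor \cite{CT} on cones and by Vasy \cite{V} on manifolds with corners. Melrose--Wunsch \cite{MW} and Melrose--Vasy--Wunsch \cite{MVW} proved that, under a nonfocusing hypothesis, it is smoother than the incident wave away from the \emph{geometric} rays, the limits of rays that miss the corner.

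These theorems concern bounded times. They do not say whether diffraction can change the distribution of eigenfunctions at leading order. Trapping along non-geometric rays is weak (see Hillairet--Wunsch \cite{HW}), so the place to look is a geometric ray that returns to a corner periodically.

Such rays are common. Periodic orbits in a polygon come in parallel families, or channels, whose edges pass through corners. Bogomolny--Schmit \cite{BS} argued that repeated grazing diffraction makes an edge behave like a Dirichlet wall. They predicted eigenfunctions, called \emph{superscars}, that resemble the Dirichlet modes of the channel, and these were later observed in microwave cavities \cite{Bexp}. The related ``bouncing ball modes'' of chaotic billiards were studied by O'Connor--Heller \cite{OH}.

Much less has been proved. Cutting off a channel mode gives a quasimode whose error is comparable to the mean spacing of the eigenvalues, which is too large to identify an eigenfunction; see Zelditch \cite{Z}. The closest result to ours is that of Hassell \cite{H}, with an appendix by Hassell--Hillairet. By varying the length of the stadium they show, for almost every length, that a sequence of eigenfunctions puts \emph{positive} mass on the bouncing ball orbits. On translation surfaces, Friedland--Uebersch\"ar \cite{FU} constructed superscarred quasimodes, with errors growing like a power of the eigenvalue.

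In the opposite direction, eigenfunctions keep mass in every neighborhood of the complement of a rectangular channel (Burq--Zworski \cite{BZ}) and in every neighborhood of the set of vertices of a polygon (Hassell--Hillairet--Marzuola \cite{HHM}). In a rational polygon, a subsequence of density one equidistributes in position (Marklof--Rudnick \cite{MR}). To our knowledge, no sequence of eigenfunctions of a polygon or of an ergodic billiard has been shown to put \emph{all} of its mass in a proper channel.

We prove this, and determine the eigenfunctions up to $o(1)$ in $L^2$. A \emph{table} is a bounded Lipschitz domain whose boundary consists of finitely many segments and smooth arcs of nonvanishing curvature. A \emph{channel} is a maximal rectangle $C=(0,a)\times(0,w)$ whose vertical sides lie in the boundary; we call $a$ its width. Precise definitions are in \S\ref{sec:geom}. Put $\Omega_\tau=\{(x,\tau y):(x,y)\in\Omega\}$, and let
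\[
\psi_{n,m}=\frac{2}{\sqrt{a\tau w}}\,\sin\frac{\pi nx}{a}\,\sin\frac{\pi my}{\tau w}
\]
on the stretched channel, with $\psi_{n,m}=0$ elsewhere.

\begin{theorem}\label{thm:tables}
Let $C$ be a channel of width $a$ in a table $\Omega$, and suppose that the widths of the other channels, if any, are irrational multiples of $a$. For almost every $\tau>0$ there are normalized Dirichlet eigenfunctions $u_{n,m}$ of $\Omega_\tau$ such that, for each $m\ge1$,
\[
\|u_{n,m}-\psi_{n,m}\|_{L^2(\Omega_\tau)}\longrightarrow0
\]
as $n\to\infty$ in a set of density one. For each $0<\beta<1/4$ the same holds along a set of density one among the pairs with $m\le n^{1/4-\beta}$. In particular, at least $cE^{5/8-\beta}$ eigenfunctions with eigenvalue below $E$ are of this kind.
\end{theorem}

The theorem applies to almost every trapezoid whose parallel sides face each other and to almost every L-shaped table. It also applies to a square with a quarter disc removed at one corner. In that case every $\Omega_\tau$ is a quotient of a dispersing billiard on a torus, and so is ergodic \cite{S}.

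On a translation surface we can treat all periodic directions.

\begin{theorem}\label{thm:surfaces}
Almost every translation surface $X$, in any stratum of genus at least two, has the following property. For every maximal cylinder $C=(\RR/L\ZZ)\times(0,w)$ in $X$ and every $m\ge1$, there are normalized eigenfunctions $u_j$, integers $n_j\to\infty$ and real numbers $\alpha_j$ such that
\[
\Big\|u_j-\frac2{\sqrt{Lw}}\cos\Big(\frac{2\pi n_jx}L+\alpha_j\Big)\sin\frac{\pi my}w\,\mathbf 1_C\Big\|_{L^2(X)}\longrightarrow0 .
\]
\end{theorem}

In genus one, by contrast, every open set carries a fixed fraction of the mass of every eigenfunction \cite{J}. Both theorems follow from a quantitative statement, Theorem~\ref{thm:main}.

The results have two limitations. They hold for almost every parameter, and so say nothing about an individual table, such as one with exactly circular arcs. For planar tables they cover only channels perpendicular to a pair of parallel sides.

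\subsection{The hypothesis}
The geometry enters through one inequality, which we call the \emph{mirror condition}. Let $k$ be a frequency that fits exactly into the channel, and consider an approximate solution of $(\pa_x^2+k^2)u=0$ that varies slowly in $y$. The condition says that $u$ is small outside the channel and on its edges.

On a torus this is false, as $e^{ikx}$ shows. In a table it holds because the horizontal chords beyond the corner have different lengths, so that $u$ cannot match the boundary condition on all of them. On a surface it holds because long horizontal orbits return with the wrong phase. No parametrix at the corner is needed.

\subsection{Structure of the proof}
Stretching in $y$ turns the Laplacian into $H_s=-\pa_x^2-s\pa_y^2$. A channel mode $\psi$ satisfies the eigenvalue equation except for a source on the edges of the channel. We restrict $H_s$ to the orthogonal complement of $\psi$ and prove two facts, each for most $s$.

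First, the response to the source is small. For nonreal $s$, the imaginary part of the equation controls $\pa_yu$, and the mirror condition applies. A positive harmonic function carries the estimate back to real $s$. This gives quasimodes whose error tends to zero.

Second, the restricted operator has no eigenvalue near that of $\psi$. The eigenfunctions that cross this level at different values of $s$ are orthogonal for an energy form in $\pa_y$. The probability of a close eigenvalue is therefore bounded by a Hilbert--Schmidt norm, which stays bounded as $k\to\infty$. By interlacing, the quasimode is then close to an eigenfunction.

The idea of varying the domain is Hassell's \cite{H}. The two estimates are modeled on those of Aizenman--Molchanov \cite{AM} and Wegner \cite{W} for random operators. The phase argument on surfaces is a form of Veech's criterion \cite{Ve}.

\subsection{Organization of the paper}
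Section~\ref{sec:geom} describes the geometry and states the mirror condition. Section~\ref{sec:slabs} proves estimates in thin horizontal slabs, which are used in \S\ref{sec:mirror} to verify it. The two averaged estimates occupy \S\ref{sec:avg}, and the theorems are proved in \S\ref{sec:main}.

\section{Geometry: channels and forms}\label{sec:geom}

\subsection{Tables}
The boundary of a table is a finite union of maximal line segments and compact smooth arcs with nowhere vanishing curvature. Call a boundary point \emph{special} if it is an endpoint of one of these, or a point of a curved arc with horizontal or vertical tangent. Deleting the horizontal chords that have a special endpoint divides $\Omega$ into finitely many \emph{cells}
\[
\{y_1<y<y_2,\ x_-(y)<x<x_+(y)\}.
\]
Each wall $x_\pm$ is constant or strictly monotone. A \emph{channel} is a cell with both walls constant.

Put $D=\min(y-y_1,y_2-y)$. Near an end of a cell, a nonconstant wall differs from its limit by a quantity behaving like $D^{1/2}$, $D$ or $D^2$. Hence such a wall satisfies
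\begin{equation}\label{eq:wall}
D\lesssim|x_\pm'|\lesssim D^{-1/2},\qquad |x_\pm''|\lesssim|x_\pm'|/D .
\end{equation}
Since $\Omega$ has no cusps, we also have
\begin{equation}\label{eq:nocusp}
D\,(1+|x_+'|+|x_-'|)\lesssim x_+-x_- .
\end{equation}

Fix a channel $C=(0,a)\times(0,w)$. Let $\rho_n$ be the minimum of $\dist(na'/a,\ZZ)$ over the widths $a'$ of the other channels, with $\rho_n=1$ if there are none.

\subsection{Translation surfaces}
We refer to \cite{MT} for the following facts. A translation surface $X$ of genus at least two has a finite nonempty set $\Sigma$ of cone points, with angles in $\{4\pi,6\pi,\dots\}$. Elsewhere it has flat coordinates $(x,y)$, defined up to translation. The holonomy $\hol:H_1(X,\Sigma;\QQ)\to\mathbb C$, obtained by integrating $dx+i\,dy$, gives local coordinates on the stratum. ``Almost every'' refers to Lebesgue measure in these coordinates.

The horizontal saddle connections divide $X$ into finitely many cylinders and minimal components. Each of these is a finite union of rectangles with horizontal and vertical sides and no cone points in their interiors. In a minimal component, every infinite forward orbit is dense.

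Call $X$ \emph{generic} if, for all linearly independent $\gamma,\gamma'\in H_1(X,\Sigma;\QQ)$, we have $\hol\gamma'\ne0$, and $\hol\gamma/\hol\gamma'$ has irrational real part and nonzero imaginary part. This condition is invariant under rotation and excludes only a null set. The following description is essentially that of \cite{EMZ}.

\begin{lemma}\label{lem:generic}
Let $X$ be generic, with horizontal cylinders $C_1,\dots,C_r$, $r\ge1$. They have the same circumference $L$, and their heights $w_i$ have irrational ratios. Each boundary circle of $C_i$ is a single saddle connection, with a minimal component on its other side. Finally, if $\gamma$ is a closed curve with $\Im\hol\gamma\ne0$, then $\Re\hol\gamma/L$ is irrational.
\end{lemma}

\begin{proof}
Let $c$ be the class of the core of $C_1$. By genericity, a horizontal saddle connection or core curve, oriented to the right, has class $qc$ with $q>0$ rational. This class has zero boundary, so the curve is closed. A simple closed curve with nonzero class is primitive in $H_1(X;\ZZ)$, so $q=1$. All these curves therefore have length $L$, and each boundary circle is a single saddle connection. If one of them had cylinders on both sides, the angle at its endpoint would be $2\pi$, which is excluded.

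Let $\gamma_i$ be a saddle connection crossing $C_i$. For $i\ne j$ and $q\in\QQ$, intersecting with the core of $C_i$ shows that $\gamma_i-q\gamma_j$ is independent of $c$. Hence $w_i\ne qw_j$. The last assertion is genericity applied to $\gamma$ and $c$.
\end{proof}

\subsection{The forms}
From now on $X$ is either a table $\Omega$, with $\cD=H^1_0(\Omega)$, or a generic surface with a horizontal cylinder $C_1$, with $\cD=H^1(X)$. Let $H_s$ be the operator with form $\|\pa_xu\|^2+s\|\pa_yu\|^2$ on $\cD$. It is unitarily equivalent to the Laplacian of $X$ stretched vertically by $\tau=s^{-1/2}$. We keep $s$ in a compact interval $J\subset(0,\infty)$.

On a table, put $C_1=C$, $k=\pi n/a$ and $\mathcal E=\operatorname{span}\{\sin kx\}$. On a surface, put $C=\bigcup C_i$, $w=w_1$, $k=2\pi n/L$ and $\mathcal E=\operatorname{span}\{e^{\pm ikx}\}$. Let $\Pi$ be the orthogonal projection onto the functions supported in $C$ whose restrictions to horizontal lines belong to $\mathcal E$. For $u\in\cD$, let $|\Pi u|_\pa$ be the $L^2$ norm of the traces of $\Pi u$, taken from inside, on the horizontal sides of the $C_i$.

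For $1\le m\le k$, set
\[
\mu=(\pi m/w)^2,\qquad \Psi=\mathcal E\cdot\sin(\pi my/w)\mathbf 1_{C_1}\subset\cD,\qquad\cD^\perp=\cD\cap\Psi^\perp .
\]
Implicit constants may depend on $X$ and $J$, but never on $n$. On a table they are independent of $m$; on a surface $m$ is fixed.

The operator $T_s=H_s-k^2-s\mu$ has form $A+sB$, where
\[
A(u,\phi)=\ang{\pa_xu,\pa_x\phi}-k^2\ang{u,\phi},\qquad B(u,\phi)=\ang{\pa_yu,\pa_y\phi}-\mu\ang{u,\phi}.
\]
Integrating by parts in $C_1$ gives, for $\psi,\psi'\in\Psi$ and $\phi\in\cD$,
\begin{equation}\label{eq:psi}
A(\psi,\phi)=0,\qquad B(\psi,\psi')=0,\qquad|B(\psi,\phi)|\lesssim m\|\psi\|\,|\Pi\phi|_\pa .
\end{equation}
We shall consider the equation
\begin{equation}\label{eq:weak}
A(u,\phi)=\ang{G,\pa_y\phi}+\ang{F,\phi},\qquad u\in\cD,\quad G,F\in L^2 ,
\end{equation}
for various classes of test functions $\phi\in\cD$.

\begin{definition}
The \emph{mirror condition} $\mathrm M(\ep)$ holds if, whenever \eqref{eq:weak} is satisfied for all $\phi\in\cD$ with $\Pi\phi=0$,
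\begin{equation}\label{eq:M}
\|u-\Pi u\|^2+|\Pi u|_\pa^2\le\ep\big(\|u\|^2+\|\pa_yu\|^2+\|G\|^2+m^{-2}\|F\|^2\big).
\end{equation}
\end{definition}

The remaining part $\Pi u$ is controlled by an ordinary differential equation. By a \emph{mode} we mean a function $\phi=e(x)\sin(\pi jy/w_i)\mathbf 1_{C_i}$ with $e\in\mathcal E$ and $j\ge1$. The modes span a dense subspace of the range of $\Pi$. Each satisfies $A(u,\phi)=0$ for all $u\in\cD$, and $B(\psi,\phi)=0$ for all $\psi\in\Psi$.

\begin{lemma}\label{lem:ode}
There is $0<c_0\le\mu/2$, with the same uniformity as the implicit constants, such that the following holds. If $\lambda\in\mathbb C$, $|\lambda-\mu|\le c_0$, $u\in\cD^\perp$, and $\ang{\pa_yu,\pa_y\phi}=\lambda\ang{u,\phi}$ for all modes $\phi\perp\Psi$, then $\|\Pi u\|\lesssim|\Pi u|_\pa$.
\end{lemma}

\begin{proof}
For a normalized mode $\phi\perp\Psi$, integration by parts gives
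\[
|(\pi j/w_i)^2-\lambda|\,|\ang{u,\phi}|\lesssim j\,|\Pi u|_\pa .
\]
Square and sum. For $i=1$, use that $\sum_{j\ne m}j^2(j^2-m^2)^{-2}$ is bounded uniformly in $m$. For $i\ne1$, use that $w_i/w$ is irrational.
\end{proof}

\section{Estimates in slabs}\label{sec:slabs}

A \emph{slab} is a region lying between two heights $y_0$ and $y_0+\delta$. For a region $Q$, put
\[
N_Q^2=\int_Q\big(|\pa_yu|^2+|G|^2+\delta^2|F|^2\big).
\]
Fix $\chi_0\in C_c^\infty(0,1)$, real with integral one, and let $\chi(y)=\delta^{-1}\chi_0((y-y_0)/\delta)$. Suppose \eqref{eq:weak} holds for test functions supported in $Q=U\times(y_0,y_0+\delta)$, and put $g(x)=\int u(x,y)\chi(y)\,dy$. The Poincar\'e inequality in $y$ and the test functions $\theta(x)\chi(y)$ give
\begin{equation}\label{eq:avg}
\|u-g\|_{L^2(Q)}\lesssim\delta N_Q,\qquad-g''-k^2g=h,\quad\|h\|_{L^2(U)}\lesssim\delta^{-3/2}N_Q ,
\end{equation}
where $h=\int(G\chi'+F\chi)\,dy$.

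Our first estimate counts the solutions that vary slowly in $y$.

\begin{lemma}\label{lem:count}
Let $\cN\subset\cD$ be a vector space, each of whose elements satisfies \eqref{eq:weak} for all $\phi\in\cD$, with some $G,F$. For small $\delta>0$, there is a subspace of $\cN$ of codimension $O(\delta^{-1}+k^{-1}\delta^{-3})$ on which $\|u\|\lesssim\delta N_X$.
\end{lemma}

\begin{proof}
Cover a table by $O(\delta^{-1})$ horizontal strips of height $\delta$. In each strip, let $U$ be the set of $x$ for which the closed vertical segment across the strip lies in $\Omega$. This open set has a bounded number of components, since $\pa\Omega$ is a finite union of arcs monotone in both coordinates. Over the complement of $U$, the Dirichlet condition and the Poincar\'e inequality give the required bound. On a surface, divide $X$ into finitely many rectangles, and these into slabs $U\times(y_0,y_0+\delta')$ with $\delta/2\le\delta'\le\delta$.

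In either case, divide each $U$ into $O(1+k^{-1}\delta^{-2})$ intervals $I$ of length at most $k\delta^2$. Impose $g=g'=0$ at the left endpoint of each. Duhamel's formula gives
\[
\|g\|_{L^2(I)}\le k^{-1}|I|\,\|h\|_{L^2(I)}\le\delta^2\|h\|_{L^2(I)} .
\]
Now use \eqref{eq:avg} and sum over the slabs.
\end{proof}

\begin{lemma}\label{lem:rect}
Let $Q$ be a slab extending across a channel or a horizontal cylinder, and let \eqref{eq:weak} hold whenever $\Pi\phi=0$. Then
\[
\|u-\Pi u\|_{L^2(Q)}\lesssim\big(\delta+(\rho k\delta)^{-1}\big)N_Q ,
\]
where $\rho=\rho_n$ on a table and $\rho=1$ on a surface.
\end{lemma}

\begin{proof}
Expand $g$ in a sine series or a Fourier series. Every frequency $\xi$ that is not removed by $1-\Pi$ satisfies $|\xi^2-k^2|\gtrsim\rho k$. For these frequencies the equation in \eqref{eq:avg} holds, so $\|(1-\Pi)g\|_{L^2(U)}\lesssim(\rho k)^{-1}\delta^{-3/2}N_Q$.
\end{proof}

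The next lemma shows that a wall that is not vertical supports no slowly varying wave. We test the equation against an incident wave together with a damped reflected wave.

\begin{lemma}\label{lem:slant}
Let $\Omega$ be a table. There are constants $C_0,\Lambda\ge1$ such that the following holds for large $k$, with $\delta=\Lambda k^{-1/2}$. Let $Q$ be the part of a cell between heights $y_0$ and $y_0+\delta$, with $D\ge C_0\delta$ on $Q$. If the cell is not a channel and \eqref{eq:weak} holds for $\phi$ supported in $\overline Q$, then $\|u\|_{L^2(Q)}\lesssim\delta N_Q$.
\end{lemma}

\begin{proof}
Constants will be independent of $\Lambda$, and $\|u\|$ denotes the norm on $Q$. Reflecting if necessary, we may assume that $x_-$ is nonconstant. Let $U$ be the interval common to all chords of $Q$, and $b$ its length. If $C_0$ is large, \eqref{eq:wall} and \eqref{eq:nocusp} give a number $\kappa$ such that, on the slab,
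\[
\kappa\le|x_-'|\le2\kappa,\qquad|x_-''|\lesssim\kappa/\delta,\qquad\kappa+\kappa^{-1}\lesssim k^{1/2},\qquad k^{-1}\le b\lesssim1 .
\]
Define $g$ on $U$ as above, and put
\[
\cG_\pm=k^{-1}e^{\pm ikx}(g'\mp ikg).
\]
Then $|g|\le\frac12(|\cG_+|+|\cG_-|)$ and $|\cG_\pm'|=|h|/k$. Outside $U$, each vertical segment in $Q$ ends on a wall, where $u=0$. Hence
\begin{equation}\label{eq:uG}
\|u\|\lesssim\delta N_Q+(b\delta)^{1/2}\max_\pm\sup_U|\cG_\pm| .
\end{equation}

Set $p=-ik(1-i\kappa^2)/(1+i\kappa^2)$. Then $|p|=k$ and $\Re p=-2k\kappa^2/(1+\kappa^4)$, and direct calculation gives
\begin{equation}\label{eq:p}
\frac{\kappa|ik-p|}{|\Re p|^{1/2}}=\frac{|ik+p|}{\kappa|\Re p|^{1/2}}=\sqrt{2k},\qquad\frac k{\kappa|ik-p|}\le\frac{\kappa+\kappa^{-1}}2\lesssim\sqrt k .
\end{equation}
Let $\zeta(x)$ be a smooth function equal to $1$ to the left of $U$ and $0$ to the right, with $|\zeta^{(j)}|\lesssim b^{-j}$. On $Q$, put
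\[
\omega=e^{px+(ik-p)x_-(y)},\qquad\phi=\chi(y)\zeta(x)(e^{ikx}-\omega).
\]
Since $\omega=e^{ikx}$ on the left wall, $\phi\in H_0^1(Q)$. Also $|\omega|=e^{(x-x_-)\Re p}\le1$. Testing \eqref{eq:weak} with $\bar\phi$ and integrating by parts in $x$, we obtain
\begin{equation}\label{eq:test}
k\int_U\zeta'\cG_+\,dx+\int_Qu\chi Z\omega=\int_Q(G\pa_y\phi+F\phi),
\end{equation}
where $Z=\zeta''+2p\zeta'+(p^2+k^2)\zeta$.

We have $\|\phi\|\lesssim\delta^{-1/2}$ and, by \eqref{eq:p},
\[
\|\pa_y\phi\|\lesssim\delta^{-3/2}+\delta^{-1/2}\kappa|ik-p|\,|\Re p|^{-1/2}\lesssim(k/\delta)^{1/2}.
\]
So the right side of \eqref{eq:test} is $O((k/\delta)^{1/2}N_Q)$.

In the second term on the left, write $\omega=\pa_y\omega/((ik-p)x_-')$ and integrate by parts in $y$. There are no boundary terms, since $u\chi=0$ on $\pa Q$. By Cauchy--Schwarz and \eqref{eq:p}, this term is at most a constant times
\[
\frac{N_Q+\delta^{-1}\|u\|}{\delta^{1/2}\kappa|ik-p|}\Big(\frac k{b^{1/2}}+\frac{|p^2+k^2|}{|\Re p|^{1/2}}\Big)\lesssim\Big(\frac k{b\delta}\Big)^{1/2}\big(N_Q+\delta^{-1}\|u\|\big).
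\]

Now $\int\zeta'=-1$ and $\int|\zeta'|\lesssim1$, while $\cG_+$ oscillates on $U$ by at most $k^{-1}b^{1/2}\|h\|_{L^2(U)}$. Therefore
\[
(b\delta)^{1/2}\sup_U|\cG_+|\lesssim k^{-1/2}\big(N_Q+\delta^{-1}\|u\|\big)+(k\delta)^{-1}N_Q .
\]
Applying this to $\bar u$ gives the same bound for $\cG_-$. By \eqref{eq:uG}, $\|u\|\lesssim\delta N_Q+\Lambda^{-1}\|u\|$. Choose $\Lambda$ large enough to absorb the last term.
\end{proof}

\section{Verification of the mirror condition}\label{sec:mirror}

\subsection{Tables}

\begin{proposition}\label{prop:table}
On a table, if $n$ is large, $\rho_n>0$ and $m\le k^{1/2}$, then $\mathrm M(\ep)$ holds with $\ep\simeq k^{-1/2}\rho_n^{-2}$.
\end{proposition}

\begin{proof}
Normalize the bracket in \eqref{eq:M} to be $1$, and take $\delta=\Lambda k^{-1/2}$, so that $N_X\lesssim1$. Extend $u$ by zero. Let $S$ be the set of points within $(C_0+1)\delta$ of the finitely many horizontal lines through special points. Cover $\Omega\setminus S$, with bounded overlap, by slabs in cells on which $D\ge C_0\delta$. Lemmas~\ref{lem:rect} and~\ref{lem:slant} give
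\[
\|u-\Pi u\|^2_{L^2(\Omega\setminus S)}\lesssim\delta^2\rho_n^{-2}.
\]
The Sobolev inequality in $y$ gives $\|u\|^2_{L^2(S)}\lesssim\delta$. This bounds the first term in \eqref{eq:M}.

The strip $S'=\{-(C_0+1)\delta<y<-C_0\delta\}$ misses $C$, and meets $\Omega$ in slabs to which the same two lemmas apply. Thus
\[
\int|u(x,0)|^2\,dx\lesssim\delta^{-1}\|u\|^2_{L^2(S')}+\delta\|\pa_yu\|^2\lesssim\delta\rho_n^{-2}.
\]
The same argument applies at $y=w$, and these two traces bound $|\Pi u|_\pa$.
\end{proof}

\subsection{Translation surfaces}

\begin{proposition}\label{prop:surface}
On a generic surface, for fixed $m$, there is a sequence $k\to\infty$ in $(2\pi/L)\ZZ$ along which $\mathrm M(\ep_k)$ holds with $\ep_k\to0$.
\end{proposition}

\begin{proof}
In each minimal component $Y$, choose an interior point $P$ with dense forward orbit, and a small rectangle $Q_0$ centered at $P$. The orbit returns to the vertical segment through $P$ at times $\ell_j$ and heights $y_j\ne0$ with $y_j\to0$. Closing it up along that segment and using Lemma~\ref{lem:generic}, we see that $\ell_j/L$ is irrational.

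Consider the closed group generated by $(e^{2\pi i\ell_j/L})_{j,Y}$ in the countable product of circles. Each coordinate is uniformly distributed under Haar measure. By Fatou's lemma, the elements whose coordinates tend to $1$ as $j\to\infty$, for some $Y$, form a null set. Choose an element $(z_j)$ outside this set, and a sequence $k\to\infty$ in $(2\pi/L)\ZZ$ with $e^{ik\ell_j}\to z_j$ for all $j$ and $Y$.

Let $(u_k,G_k,F_k)$ be as in the mirror condition, with the bracket in \eqref{eq:M} equal to $1$. We must show that the left side tends to zero, and we may pass to subsequences freely.

Let $Q$ be a rectangle, possibly immersed, whose interior lies in the interior of $Y$. For fixed $\delta$, \eqref{eq:avg} shows that on each slab of $Q$ the average $g$ is within $O(1/k)$ of a combination of $e^{\pm ikx}$. Letting $k\to\infty$ and then $\delta\to0$, we find that
\[
u_k-e^{ikx}f_k^+(y)-e^{-ikx}f_k^-(y)\longrightarrow0\quad\text{in }L^2(Q).
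\]
As $e^{\pm ikx}$ are asymptotically orthogonal, we may take $f^\pm_k$ to be the mean in $x$ of $e^{\mp ikx}u_k$. These functions are bounded in $H^1$, so they converge uniformly along a subsequence, to $f_Q^\pm$ say. By a diagonal argument this holds simultaneously for any countable family of rectangles.

On overlaps the coordinates $x$ differ by constants. Hence the moduli $|f^\pm_Q|$ fit together into continuous functions on the interior of $Y$, constant along horizontal orbits. Compare $Q_0$ with a thin rectangle following the orbit of $P$ up to time $\ell_j$, at both of its ends. This gives
\[
f^\pm_{Q_0}(y_j)=z_j^{\pm1}f^\pm_{Q_0}(0).
\]
Since $y_j\to0$ and $z_j\not\to1$, we have $f^\pm_{Q_0}(0)=0$. The orbit is dense, so every $f_Q^\pm$ vanishes. As $Y$ is a finite union of rectangles, $\|u_k\|_{L^2(Y)}\to0$.

By Lemma~\ref{lem:generic}, each boundary circle of $C$ is a side of a thin rectangle in some $Y$. Since $\pa_yu_k$ is bounded, the trace of $u_k$ on that circle tends to zero in $L^2$, so $|\Pi u_k|_\pa\to0$. Finally, $\|u_k-\Pi u_k\|_{L^2(C)}\to0$ by Lemma~\ref{lem:rect} with $\delta\simeq k^{-1/2}$.
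\end{proof}

\section{Averaging in the parameter}\label{sec:avg}

Throughout this section we assume
\begin{equation}\label{eq:small}
\mathrm M(\ep),\qquad\ep m^2\le c_1,\qquad0<d\le c_1 ,
\end{equation}
where $c_1$ is a sufficiently small constant. Choose a compact interval $J'\subset(0,\infty)$ containing $J$ in its interior, and put
\[
\cK=\{\sigma:\Re\sigma\in J',\ -1\le\Im\sigma\le0\}.
\]
Let $T_s^\perp$ be the self-adjoint operator on $\Psi^\perp$ with form $A+sB$ on $\cD^\perp$.

\subsection{The quasimodes}
The form $B$ is indefinite, but it is positive on solutions.

\begin{lemma}\label{lem:coercive}
Suppose $\sigma\in\cK$, $|z|\lesssim d$ and $\psi\in\Psi$, possibly zero. If $v\in\cD^\perp$ satisfies
\begin{equation}\label{eq:v}
(A+\sigma B)(v,\phi)-z\ang{v,\phi}=B(\psi,\phi)\qquad\text{for all }\phi\in\cD^\perp ,
\end{equation}
then
\[
\|v\|^2+|\Pi v|_\pa^2\lesssim\ep\|\pa_yv\|^2,\qquad B(v,v)\ge\tfrac12\|\pa_yv\|^2 .
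\]
\end{lemma}

\begin{proof}
If $\Pi\phi=0$, then $\phi\in\cD^\perp$ and $B(\psi,\phi)=0$ by \eqref{eq:psi}. So $\mathrm M(\ep)$ applies with $G=-\sigma\pa_yv$ and $F=(\sigma\mu+z)v$. Testing \eqref{eq:v} with modes shows that Lemma~\ref{lem:ode} applies with $\lambda=\mu+z/\sigma$. Together these give
\[
\|v\|^2+|\Pi v|_\pa^2\lesssim\ep\big(\|\pa_yv\|^2+m^2\|v\|^2\big).
\]
Both assertions follow because $\ep m^2$ is small.
\end{proof}

\begin{lemma}\label{lem:quasi}
Let $0<\theta\le d$. For $s\in J$ outside a set of measure $O(m^2\ep/\theta)$, every unit vector $\psi\in\Psi$ has an approximation $\tilde\psi$ in the domain of $T_s$ with
\[
\|\tilde\psi-\psi\|\lesssim(\theta/d)^{1/2},\qquad\|T_s\tilde\psi\|\lesssim(\theta d)^{1/2}.
\]
\end{lemma}

\begin{proof}
Take $z=id$ in \eqref{eq:v}. If $v$ is a solution, put $q=B(v,\psi)$. Choosing $\phi=v$ and taking imaginary parts gives
\begin{equation}\label{eq:im}
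\Im q=d\|v\|^2+|\Im\sigma|\,B(v,v)\ge0 .
\end{equation}
For $\psi=0$ this forces $v=0$. The form in \eqref{eq:v} is coercive modulo a compact term, so the Fredholm alternative gives a unique solution $v=v_\psi(\sigma)$, holomorphic near $\cK$.

Fix $\psi$ with $\|\psi\|\lesssim1$ and an interior point $\sigma_0$ of $\cK$. At $\sigma_0$, \eqref{eq:im}, \eqref{eq:psi} and Lemma~\ref{lem:coercive} give
\[
\|\pa_yv\|^2\lesssim|q|\lesssim m|\Pi v|_\pa\lesssim m\ep^{1/2}\|\pa_yv\| .
\]
Hence $|q(\sigma_0)|\lesssim m^2\ep$. The function
\[
\Re\frac q{q+i\theta}=\frac{|q|^2+\theta\Im q}{|q+i\theta|^2}
\]
is harmonic and nonnegative on $\cK$. It is at least $1/4$ where $|q|\ge\theta$, and at most $|q|/\theta$ everywhere. Harmonic measure from $\sigma_0$ dominates a multiple of Lebesgue measure on $J$. Consequently
\[
\big|\{s\in J:|q(s)|\ge\theta\}\big|\lesssim m^2\ep/\theta .
\]

Since $\dim\Psi\le2$, we may apply this to at most four vectors and polarize. Outside a set of measure $O(m^2\ep/\theta)$, we then have $|B(v_\psi(s),\psi')|\lesssim\theta$ for all unit $\psi,\psi'\in\Psi$. By \eqref{eq:im}, also $\|v_\psi\|^2\lesssim\theta/d$.

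Put $\tilde\psi=\psi-sv_\psi$. By \eqref{eq:psi} and \eqref{eq:v}, for $\phi\in\cD^\perp$ and $\psi'\in\Psi$,
\[
(A+sB)(\tilde\psi,\phi)=-isd\ang{v_\psi,\phi},\qquad(A+sB)(\tilde\psi,\psi')=-s^2B(v_\psi,\psi').
\]
Thus $\tilde\psi$ is in the domain of $T_s$, and $\|T_s\tilde\psi\|\lesssim d\|v_\psi\|+\theta\lesssim(\theta d)^{1/2}$.
\end{proof}

\subsection{The other eigenvalues}

\begin{lemma}\label{lem:gap}
The set of $s\in J$ for which $T_s^\perp$ has an eigenvalue in $[-d,d]$ has measure $O(d)$.
\end{lemma}

\begin{proof}
\emph{Step 1: crossings.} Let $E_i(s)$ and $u_i(s)$ be the eigenvalues and a complete orthonormal family of eigenvectors of the form of $H_s$ restricted to $\cD^\perp$. They can be chosen analytic in $s\in J$, since this is a holomorphic family of type (B) with compact resolvent \cite[Ch.~VII, \S\S3--4]{K}. Then $E_i'=\|\pa_yu_i\|^2$. Put
\[
\lambda_i(s)=\frac{E_i(s)-k^2}s,\qquad B_\lambda(u,\phi)=\ang{\pa_yu,\pa_y\phi}-\lambda\ang{u,\phi}.
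\]
The eigenvalues of $T_s^\perp$ are $s(\lambda_i-\mu)$, and $\lambda_i'=B_{\lambda_i}(u_i,u_i)/s$.

Fix a real $\lambda$ with $|\lambda-\mu|\le d/\min J$. Call $(i,s)$ a \emph{crossing} if $\lambda_i(s)=\lambda$. At a crossing,
\begin{equation}\label{eq:cross}
(A+sB_\lambda)(u_i,\phi)=0\qquad\text{for all }\phi\in\cD^\perp .
\end{equation}
Lemma~\ref{lem:coercive}, with $\psi=0$, gives $\|u_i\|^2\lesssim\ep\|\pa_yu_i\|^2$. Hence $B_\lambda(u_i,u_i)>0$, and $\lambda_i'>0$ at every crossing. So each branch crosses at most once, at $s=s_i$ say. Since $E_i(s_i)\lesssim k^2$ and $E_i$ is increasing, the Weyl upper bound shows that there are $O(k^2)$ crossings.

Put $v_i=u_i(s_i)/B_\lambda(u_i,u_i)^{1/2}$, so that $1/\lambda_i'(s_i)=s_i\|v_i\|^2$. Changing variables from $s$ to $\lambda$ on each branch reduces the lemma to the bound
\begin{equation}\label{eq:HS}
\sum_i\|v_i\|^2\lesssim1 ,
\end{equation}
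uniformly in $\lambda$.

\emph{Step 2: orthogonality.} The $v_i$ are orthonormal for $B_\lambda$. If $s_i\ne s_j$, then \eqref{eq:cross} gives $(s_i-s_j)B_\lambda(v_i,v_j)=0$. If $s_i=s_j$ and $i\ne j$, then $\ang{u_i,u_j}=0$. Differentiating the eigenvalue equation for $u_i$ and pairing with $u_j$ gives $\ang{\pa_yu_i,\pa_yu_j}=0$ as well.

Let $\cN$ be their span. For $u=\sum c_iv_i$, put
\[
\|u\|_B^2=B_\lambda(u,u)=\sum|c_i|^2,\qquad\tilde u=\sum s_ic_iv_i .
\]
Then $\|\tilde u\|_B\lesssim\|u\|_B$. By \eqref{eq:cross}, equation \eqref{eq:weak} holds for all $\phi\in\cD^\perp$, with
\[
G=-\pa_y\tilde u,\qquad F=\lambda\tilde u .
\]
Each $v_i$ satisfies the hypothesis of Lemma~\ref{lem:ode} with the same $\lambda$, and hence so does $u$.

Let $\nu$ be the maximum of $\|u\|^2/\|u\|_B^2$ on the finite-dimensional space $\cN$. Then $\|\pa_yu\|^2\le(1+\lambda\nu)\|u\|_B^2$, and similarly for $\tilde u$. So $\mathrm M(\ep)$ and Lemma~\ref{lem:ode} give $\nu\lesssim\ep(1+m^2\nu)$, whence $\nu\lesssim\ep\lesssim m^{-2}$. It follows that on $\cN$
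\begin{equation}\label{eq:N}
m\|u\|+\|\pa_yu\|+\|G\|+m^{-1}\|F\|\lesssim\|u\|_B .
\end{equation}

\emph{Step 3: singular values.} The sum in \eqref{eq:HS} equals $\sum a_l^2$, where $a_1\ge a_2\ge\cdots$ are the singular values of the inclusion $(\cN,\|\cdot\|_B)\to L^2$.

Impose the conditions $B_\lambda(\tilde u,\psi)=0$ for $\psi\in\Psi$, of which there are at most two. Since $A(u,\psi)=0$, equation \eqref{eq:weak} then holds for all $\phi\in\cD$. By Lemma~\ref{lem:count} and \eqref{eq:N}, on a subspace of codimension $O(\delta^{-1}+k^{-1}\delta^{-3})$ we have
\[
\|u\|\lesssim\min\big(\delta+m\delta^2,\ m^{-1}\big)\|u\|_B\lesssim\delta\|u\|_B .
\]
The min--max principle now gives $a_l\lesssim l^{-1}+(kl)^{-1/3}$. As $\dim\cN\lesssim k^2$,
\[
\sum_la_l^2\lesssim\sum_{l\lesssim k^2}\big(l^{-2}+(kl)^{-2/3}\big)\lesssim1 .
\]
This proves \eqref{eq:HS}.
\end{proof}

\section{Concentration theorem}\label{sec:main}

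\begin{theorem}\label{thm:main}
Assume $\mathrm M(\ep)$, and let $0<t\le1/2$. Put $d=m\ep^{1/2}/t$. For all $s\in J$ outside a set of measure $O(d)$, the operator $H_s$ has $\dim\Psi$ real orthonormal eigenfunctions, each within distance $t$ of $\Psi$ in $L^2$, whose eigenvalues satisfy $|E-k^2-s\mu|<d$.
\end{theorem}

\begin{proof}
We may assume $d\le c_1$, since otherwise the exceptional set can be all of $J$. Then \eqref{eq:small} holds. Take $\theta=ct^2d$ with $c$ small, and remove the sets given by Lemmas~\ref{lem:quasi} and~\ref{lem:gap}. Their total measure is $O(m^2\ep/\theta+d)=O(d)$.

Let $P$ be the spectral projection of $T_s$ on $(-d,d)$. For a unit vector $\psi\in\Psi$,
\begin{equation}\label{eq:P}
\|(1-P)\psi\|\le\|\psi-\tilde\psi\|+d^{-1}\|T_s\tilde\psi\|\le t .
\end{equation}
So $P$ is injective on $\Psi$.

Put $r=\dim\Psi$. By min--max, the $j$th eigenvalue of $T_s^\perp$ lies between the $j$th and $(j+r)$th eigenvalues of $T_s$. Since $T_s^\perp$ has no eigenvalue in $[-d,d]$, the rank of $P$ is at most $r$. Thus the range of $P$ and $\Psi$ have the same dimension. The gap between subspaces of equal finite dimension is symmetric, so \eqref{eq:P} shows that every unit vector in the range of $P$ is within $t$ of $\Psi$. Take a real orthonormal basis of this range consisting of eigenfunctions.
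\end{proof}

Combining this with Proposition~\ref{prop:table} gives a rate.

\begin{corollary}\label{cor:rate}
Let $C$ be a channel in any table, and let $\tau$ range over a compact subinterval of $(0,\infty)$. Suppose $\rho_n>0$ and $0<t\le1$. The set of $\tau$ for which no normalized eigenfunction of $\Omega_\tau$ is within $t$ of $\psi_{n,m}$ has measure
\[
O\Big(\frac m{n^{1/4}\rho_n\,t}\Big).
\]
\end{corollary}

(The bound is trivial if $n$ is bounded or $m>k^{1/2}$.)

\begin{proof}[Proof of Theorem~\ref{thm:tables}]
Let $u_{n,m}$ be a normalized eigenfunction closest to $\psi_{n,m}$. Fix $\beta$, and call a pair with $m\le n^{1/4-\beta}$ \emph{bad} if $\|u_{n,m}-\psi_{n,m}\|>n^{-\beta/2}$. Fix also $\rho>0$ and a compact interval of $\tau$.

Among the pairs with $N\le n<2N$ and $m\le n^{1/4-\beta}$, consider the fraction that are bad and have $\rho_n\ge\rho$. By Corollary~\ref{cor:rate}, its integral in $\tau$ is $O(\rho^{-1}N^{-\beta/2})$. This is summable over dyadic $N$, so the fraction tends to zero along dyadic $N$ for almost every $\tau$.

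The ratios $a'/a$ are irrational. By equidistribution, the pairs with $\rho_n<\rho$ have upper density $O(\rho)$. Letting $\rho\to0$ through a sequence, we find that the bad pairs have density zero for almost every $\tau$. Countably many values of $\beta$ suffice, because the estimate for fixed $\beta$ tolerates a loss of $N^{\beta/4}$ in the number of pairs. For fixed $m$, the same argument applies with the threshold $n^{-1/8}$.

Finally, the $\psi_{n,m}$ are orthonormal, so distinct good pairs with $n$ large give linearly independent eigenfunctions. We may take them to be those of Theorem~\ref{thm:main}, whose eigenvalues are $O(n^2)$. There are at least $cE^{5/8-\beta/2}$ good pairs with $n\le c'E^{1/2}$, which gives the count.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Fix $m$. Let $X$ be generic, and rotate it so that the given cylinder is horizontal. By Proposition~\ref{prop:surface}, there is a sequence $k\to\infty$ along which $\mathrm M(\ep_k)$ holds with $\sum\ep_k^{1/4}<\infty$. Apply Theorem~\ref{thm:main} with $t=\ep_k^{1/4}$, and then the Borel--Cantelli lemma. For almost every $\tau$, the stretched surface has real eigenfunctions whose distance from the corresponding space $\Psi$ tends to zero. The real unit vectors of $\Psi$ are exactly the functions in the statement of the theorem.

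It remains to remove the stretch. A cylinder persists under small deformations of the surface. So the pairs $(X,C)$ form a manifold covered by countably many period charts, which projects to the stratum by a local diffeomorphism. Stretching perpendicular to $C$ defines a smooth flow $g_\tau$ on this manifold.

Let $\mathcal B$ be the set of pairs for which the conclusion fails. It is a Borel set, since eigenvalues and spectral projections vary continuously with $X$. We have shown that, for almost every $(X,C)$, the set of $\tau$ with $g_\tau(X,C)\in\mathcal B$ is null. By Fubini's theorem, $g_\tau^{-1}\mathcal B$ is null for some $\tau$. Hence $\mathcal B$ is null, and so is its projection to the stratum. Take the union over $m$.
\end{proof}

The Schr\"odinger equation on a flat two-torus or a rectangle is observable from every nonempty open set \cite{J}. This fails as soon as the corners diffract in the manner described above.

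\begin{corollary}
Let $X$ and $C$ be a stretched table and its channel, or a surface and a cylinder, for which the conclusion of Theorem~\ref{thm:tables} or~\ref{thm:surfaces} holds. Then a sequence of normalized eigenfunctions tends to zero in $L^2(X\setminus C)$. In particular, there are no constants $T,K$ such that
\[
\|f\|^2_{L^2(X)}\le K\int_0^T\|e^{it\Delta}f\|^2_{L^2(X\setminus C)}\,dt\qquad\text{for all }f\in L^2(X).
\]
\end{corollary}

\begin{proof}
The limiting modes vanish outside $C$, and $|e^{it\Delta}u|=|u|$ for an eigenfunction $u$.
\end{proof}

Thus the neighborhood of the complement of the channel in \cite{BZ} cannot be replaced by the complement itself. Likewise, the subsequence in \cite{MR} cannot be replaced by the full sequence, already for L-shaped tables.

\end{document}
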